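\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hyb}{\mathrm{hyb}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\tilde}{\widetilde}

\title[Convergence of K\"ahler Laplacians]{Convergence of K\"ahler Laplacians towards a non-Archimedean Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, along a degenerating family of polarized projective manifolds of any dimension, the non-Archimedean limit of the volume forms of K\"ahler metrics determines the limit of their Laplacians. Suppose that the volume forms converge on the Berkovich hybrid space and that their densities grow subpolynomially. Then the rescaled eigenvalues, eigenfunctions and heat semigroups converge to those of a canonical operator on the Berkovich space. This operator is the linearization of the non-Archimedean Monge--Amp\`ere operator, and it has compact resolvent. No curvature bound is assumed. The growth condition cannot be relaxed to polynomial growth, and it is automatic when the Ricci curvature is nonpositive.
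\end{abstract}

\maketitle

\section{Introduction}

A K\"ahler form $\omega$ on a compact connected complex manifold of dimension $n$ gives a probability measure $\omega^n/\int\omega^n$ and a Laplace--Beltrami operator, whose eigenvalues we write as
$$0=\lambda_0(\omega)<\lambda_1(\omega)\le\lambda_2(\omega)\le\cdots.$$
Within a fixed cohomology class the measure determines the metric, and hence the spectrum. We show that this remains true in the limit when the manifold degenerates.

Let $X\to\D^*$ be a family of projective manifolds of dimension $n$ with a relatively ample line bundle $L$ of degree $V=(L_t^n)$. Let $\X\to\D$ be a polarized semistable model, as in Section \ref{subModels}. Such a model exists after a finite base change and after replacing $L$ by a multiple. The \emph{hybrid space} $X^\hyb$ is obtained by placing the Berkovich space $X^\an$ of $X$ over the puncture \cite{Ber09,BJ17}. The dual complex $\Gamma$ of $\X_0$ sits inside $X^\an$.

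Many natural volume forms on $X_t$ are known to converge on $X^\hyb$. For curves, Shivaprasad \cite{Shi20} and Amini--Nicolussi \cite{AN25} proved that the Bergman measures converge to the Zhang measure of \cite{Zha93}. Calabi--Yau measures were treated in \cite{BJ17}, and K\"ahler--Einstein measures in \cite{PS22}.

Much less is known about the Laplacians. For curves, the limit should be a Laplacian on a graph, as in \cite{BR07}. See \cite{Bur90} for hyperbolic metrics and \cite{AN22} for Bergman metrics. In higher dimension, Cao \cite{Cao26} found the order of magnitude of the small eigenvalues for metrics induced from the total space. He also pointed out that a general spectral object on $X^\an$, with a convergence theorem comparable to the one for curves, was not available. The difficulty is that the Dirichlet integral $\int df\wedge d^cf\wedge\omega^{n-1}$ depends on the metric when $n\geq 2$. The metrics may collapse, and they need not satisfy the lower Ricci bound required by \cite{CC00}.

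There is a natural candidate for the limit. Let $\mu_0$ be a probability measure on $\Gamma$. By \cite{BFJ15,BGJKM20}, there is a continuous solution $\varphi_0$ of the non-Archimedean Monge--Amp\`ere equation $(\theta+dd^c\varphi_0)^n=V\mu_0$. For model functions $f,g$ on $X^\an$, put
$$\E_0(f,g)=-\frac nV\int_{X^\an}f\,dd^cg\wedge(\theta+dd^c\varphi_0)^{n-1},$$
and define
\begin{equation}\label{eqMinMax}
\kappa_k(\mu_0)=\inf_W\ \max_{f\in W\setminus\{0\}}\frac{\E_0(f,f)}{\int f^2\,d\mu_0}\in[0,\infty].
\end{equation}
Here $W$ runs over the $(k+1)$-dimensional spaces of model functions that inject into $L^2(\mu_0)$, and the infimum of the empty set is $\infty$.

Write $\ell=\log|t|^{-1}$. Let $dV$ be the volume form on $X_t$ given by a smooth metric on $K_{\X/\D}$. Given $t_j\to0$, we call a sequence of smooth positive probability measures $\mu_j$ on $X_{t_j}$ \emph{admissible} if it converges weakly on $X^\hyb$ and
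\begin{equation}\label{eqGrowth}
\mu_j\le e^{o(\ell_j)}\,dV.
\end{equation}
Every sequence satisfying \eqref{eqGrowth} has an admissible subsequence, and the possible limits are exactly the probability measures on $\Gamma$ (Lemma \ref{lemAdmissible}). Our main result is the following.

\begin{mainthm}\label{thmA}
Let $\omega_j\in c_1(L)$ be K\"ahler forms on $X_{t_j}$ such that $\mu_j=\omega_j^n/V$ is admissible, with limit $\mu_0$. Then for every $k\ge0$,
$$\lim_{j\to\infty}\frac{\log|t_j|^{-1}}{2\pi}\,\lambda_k(\omega_j)=\kappa_k(\mu_0).$$
\end{mainthm}

Condition \eqref{eqGrowth} holds whenever $\mathrm{Ric}(\omega_j)\le0$ (Lemma \ref{lemRicci}). So for such metrics, convergence of the measures alone implies convergence of all the rescaled eigenvalues. This applies to each of the convergence theorems quoted above. The conclusion fails if $e^{o(\ell_j)}$ is replaced by $e^{\varepsilon\ell_j}$, for any $\varepsilon>0$ (Section \ref{subExamples}).

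The first step in the proof is the convergence of the potentials. Fix a K\"ahler form $\theta$ on $\X$ in the class of the polarization.

\begin{mainthm}\label{thmB}
In Theorem \ref{thmA}, write $\omega_j=\theta+\ell_j\,dd^c\varphi_j$ with $\int\varphi_j\,d\mu_j=0$, and normalize $\int\varphi_0\,d\mu_0=0$. Then $\varphi_j\to\varphi_0$ uniformly on $X^\hyb$.
\end{mainthm}

For Calabi--Yau metrics, this convergence is due to Y.~Li \cite{Li25}. We need it for arbitrary limit measures, because we will perturb the measure.

We also show that the numbers $\kappa_k(\mu_0)$ are the eigenvalues of an operator, and that this operator linearizes the non-Archimedean Monge--Amp\`ere equation. We say that $f_j\in L^2(\mu_j)$ converges \emph{strongly} to $f\in L^2(\mu_0)$ if $f_j\mu_j\to f\mu_0$ weakly and $\|f_j\|_2\to\|f\|_2$.

\begin{mainthm}\label{thmC}
For every probability measure $\mu_0$ on $\Gamma$ there is a self-adjoint operator $\Delta_0$ on $L^2(\mu_0)$, whose kernel is the constants, with the following properties.
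\begin{enumerate}
\item The operator $-\Delta_0$ has compact resolvent and bounded eigenfunctions. Its eigenvalues are the finite $\kappa_k(\mu_0)$. For $\kappa\ge2$, at most $C(\kappa\log\kappa)^n$ of them are $\le\kappa$, with $C$ independent of $\mu_0$.
\item Let $h\in L^\infty(\mu_0)$ have mean zero. Let $\varphi_0^s$ solve $(\theta+dd^c\varphi_0^s)^n=V(1+sh)\mu_0$ with $\int\varphi_0^s\,d\mu_0=0$. Then $(\varphi_0^s-\varphi_0)/s\to\Delta_0^{-1}h$ in $L^2(\mu_0)$ as $s\to0$.
\item In Theorem \ref{thmA}, let $\Delta_j\le 0$ be $\ell_j/2\pi$ times the Laplacian of $\omega_j$. For $\tau>0$ and $g\in C^0(X^\hyb)$, we have $e^{\tau\Delta_j}g\to e^{\tau\Delta_0}g$ strongly and $\operatorname{Tr}e^{\tau\Delta_j}\to\operatorname{Tr}e^{\tau\Delta_0}$. Given orthonormal eigenbases $(f_{j,k})_k$ of the $\Delta_j$, the $f_{j,k}$ with $\kappa_k(\mu_0)<\infty$ converge strongly along a subsequence to an orthonormal eigenbasis of $\Delta_0$.
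\end{enumerate}
\end{mainthm}

To prove Theorem \ref{thmB}, we show that $\varphi_j$ is bounded above by a Lipschitz function on $\Gamma$ that is close to it in $L^1(\mu_j)$. This gives convergence in energy, which we then improve to uniform convergence. As in \cite{Li25}, we use Demailly's approximation by Bergman kernels.

To prove Theorems \ref{thmA} and \ref{thmC}, we replace the linear equation $\Delta_jv=h$ by the Monge--Amp\`ere equation for the measure $(1+sh)\mu_j$. The resulting error has energy $O(s)$, uniformly in $j$. Theorem \ref{thmB} applies to the nonlinear equation, so it gives compactness for the linear one and identifies the limit. Auxiliary Monge--Amp\`ere equations were used to bound Green operators by Guo--Phong--Sturm \cite{GPS24} and Guedj--T\^o \cite{GT25}. In degenerating families they were used by Cao \cite{Cao26}, together with Li's Skoda inequality \cite{Li24}. Our bounds in Section \ref{secEstimates} follow that method. The new point is to use such equations to obtain convergence.

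\subsection{Two examples}\label{subExamples}
For $n=1$, the form $V\E_0$ is $\int(f')^2dx$. Theorem \ref{thmA} and \cite{Shi20} show that the eigenvalues of the Bergman metric, multiplied by $\ell/2\pi$, tend to those of $\int_\Gamma(f')^2dx\big/\int f^2d\mu_{\mathrm{Zh}}$. Suppose that $\X_0$ is a triangle of elliptic curves. The Zhang measure has mass $1$ at each vertex and density $\frac13$ on each edge. Solving the equation edge by edge shows that the limits are the numbers $3a^2$ with $2\cos a-3a\sin a\in\{2,-1\}$. The least positive one is about $2.55$.

Next, let $\X=\mathbb P^1\times\D$ and $t_j=e^{-j}$, and fix $\varepsilon>0$. Let $\mu_j$ be the average of the Fubini--Study measure and its image under $z\mapsto j^{-1}+t_j^{\varepsilon}z$. Then $\mu_j\le Ce^{2\varepsilon\ell_j}dV$. A nonzero holomorphic germ in $z$ has size $e^{o(\ell_j)}$ on the disk $|z-j^{-1}|\le t_j^{\varepsilon/2}$. So $\mu_j$ tends to the Dirac mass at the Gauss point, for which $\kappa_1=\infty$. Now take the function that goes from $0$ to $1$, linearly in $\log|z-j^{-1}|$, between the radii $t_j^{2\varepsilon/3}$ and $t_j^{\varepsilon/3}$. Its Rayleigh quotient gives $\limsup\frac{\ell_j}{2\pi}\lambda_1\le12/\varepsilon$. Thus \eqref{eqGrowth} cannot be relaxed to a polynomial bound.

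\subsection*{Further questions}
We obtain $L^2$ convergence of the eigenfunctions, and we do not know when it is uniform. We make no claim about Gromov--Hausdorff convergence. It would also be interesting to allow a base of higher dimension, and to prove parts (1) and (2) of Theorem \ref{thmC} over $p$-adic fields.

\subsection*{Structure of the paper}
Section \ref{secPrelim} contains preliminaries, and Section \ref{secHybrid} concerns the hybrid space. Section \ref{secSections} bounds potentials by means of holomorphic sections. Section \ref{secEstimates} gives uniform estimates for the Laplacian, the key one being Proposition \ref{propLinear}. Theorem \ref{thmB} is proved in Section \ref{secPotentials}, and Theorems \ref{thmA} and \ref{thmC} in Section \ref{secSpectrum}.

\section{Preliminaries}\label{secPrelim}

\subsection{Families and models}\label{subModels}
A \emph{polarized semistable model} is a projective map $\X\to\D$ with connected fibers from a complex manifold, smooth over $\D^*$, together with a relatively ample line bundle $\LL$ extending $L$. We require $\X_0=\sum_{i\in I}E_i$ to be a reduced simple normal crossing (snc) divisor whose nonempty intersections $E_J=\bigcap_{i\in J}E_i$ are connected. For a family that is meromorphic at $0$, semistable reduction \cite{KKMS} provides such a model after a base change and after replacing $L$ by a multiple.

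We shrink $\D$ freely, and always take $t$ small enough that $\ell\ge1$. Constants $C,c>0$ do not depend on $t$. We put $dd^c=\frac i\pi\partial\bar\partial$, and fix a metric $|\cdot|$ on $\LL$ whose curvature $\theta$ is K\"ahler on $\X$.

By a \emph{higher model} we mean an snc model $\X'$, possibly with nonreduced special fiber, obtained by blowing up an ideal cosupported on $\X_0$. For a vertical divisor $D$ on $\X'$, let $g_D=-\log|s_D|$, where $s_D$ is the canonical section of $\mathcal O(D)$ and the metric is smooth. We extend this notation linearly to $\R$-divisors. Put
$$\Log=\ell^{-1}(g_{E_i})_{i\in I}\colon X\to\R^I.$$
The dual complex $\Gamma\subset\R^I$ is the union of the standard simplices $\sigma_J$ with $E_J\neq\emptyset$.

\subsection{The logarithmic metric}
Cover $\X_0$ by the interiors of finitely many closed coordinate polydisks $U_a$. We take the coordinates $(z_0,\dots,z_p,y_1,\dots,y_{n-p})$ to be defined on a larger polydisk, with $t=z_0\cdots z_p$. Let $J_a\subset I$ index the components that meet $U_a$. For $x=(z,y)\in U_a$ and a small fixed $\epsilon>0$, set
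$$B_x(w)=\big(z_0e^{-\epsilon(w_1+\dots+w_p)},\,z_1e^{\epsilon w_1},\dots,z_pe^{\epsilon w_p},\,y_1+\epsilon w_{p+1},\dots,y_{n-p}+\epsilon w_n\big).$$
This is holomorphic in $(x,w)$ near $U_a\times\overline{P_3}$, where $P_r\subset\C^n$ is the polydisk of radius $r$. For $x\in X_t$ it embeds $P_3$ in $X_t$, and we write $B_x(r)$ for the image of $P_r$. For each $x$ we use the first $U_a$ that contains it.

Fix a smooth Hermitian metric on $T_{\X/\D}(-\log\X_0)$. It induces a distance $d$ and a volume form on $X_t$, which we take as $dV$. Its pullback by $B_x$ is uniformly comparable to the Euclidean metric.

\begin{lem}\label{lemDistance}
The volume of $X_t$ is $O(\ell^n)$. For $x,x'\in X_t$ we have
$$d(x,x')\le C(1+\ell\,|\Log x-\Log x'|).$$
\end{lem}

\begin{proof}
In logarithmic coordinates, $U_a\cap X_t$ is the product of a simplex of size $\ell+O(1)$, a compact torus and a polydisk. This gives the volume bound, and the distance bound when $x,x'$ lie in the same $U_a$. It also shows that $\Log(U_a\cap X_t)$ is within Hausdorff distance $O(1/\ell)$ of $\sigma_{J_a}$.

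Let $\xi\in\sigma_J$. If the interiors of $U_a$ and $U_b$ share a point of $E_J$, a small chart at that point contains a point of $U_a\cap U_b\cap X_t$ at which $\Log=\xi+O(1/\ell)$. Since $E_J$ is connected, any two points with $\Log=\xi+O(1/\ell)$ that lie in charts meeting $E_J$ are therefore at distance $O(1)$. Finally, any $\xi,\xi'\in\Gamma$ are joined by a path of length at most $C|\xi-\xi'|$ that consists of boundedly many segments, each inside a simplex. Apply the two preceding estimates along this path.
\end{proof}

\begin{lem}\label{lemRicci}
If $\omega\in c_1(L)$ is K\"ahler on $X_t$ and $\mathrm{Ric}(\omega)\le0$, then $\omega^n\le C\,dV$.
\end{lem}

\begin{proof}
The density of $B_x^*\omega^n$ has plurisubharmonic (psh) logarithm, so it is subharmonic. Its integral is at most $V$, so its value at the origin is bounded.
\end{proof}

\subsection{The complex Monge--Amp\`ere equation}
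A \emph{potential} on $X_t$ is a smooth function $u$ such that $\theta_u:=\theta|_{X_t}+\ell\,dd^cu\ge0$. Note the factor $\ell$. Put
$$\MA(u)=\theta_u^n/V,\qquad I(u,u')=\int(u-u')\big(\MA(u')-\MA(u)\big).$$
By \cite{Yau78}, every smooth positive probability measure is $\MA(\varphi)$ for a potential $\varphi$, unique up to a constant, and $\theta_\varphi$ is K\"ahler. We use two standard estimates.

\begin{itemize}
\item[(P1)] Let $\vartheta$ be a K\"ahler form on a compact $n$-fold, and let $\mu$ be a smooth positive probability measure. Suppose that $\int e^{-\alpha u}d\mu\le B$ for all $\vartheta$-psh $u$ with $\sup u=0$. Then the solution of $(\vartheta+dd^c\varphi)^n=(\int\vartheta^n)\mu$ satisfies $\osc\varphi\le C(n,\alpha,B)$. This is the estimate of \cite{Kol98}, in the form of \cite[Theorem A]{DGG23}.
\item[(P2)] If the potentials $u,u',\rho,\rho'$ have oscillation at most $M$ and $\gamma=2^{-n}$, then
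$$\Big|\int(u-u')\big(\MA(\rho)-\MA(\rho')\big)\Big|\le C(n)\,I(u,u')^\gamma M^{1-\gamma}.$$
This is the iterated Cauchy--Schwarz inequality of \cite[Appendix A]{BBJ21}, applied to the form $\theta/\ell$.
\end{itemize}

\subsection{The Berkovich space}
Let $X^\an$ be the analytification of $X$ over $\C(\!(t)\!)$, with $v(t)=1$. We recall some facts from \cite{BFJ16,BFJ15}. The complex $\Gamma$ embeds in $X^\an$, and $r(v)=(v(E_i))_i$ is a retraction onto it. The space $X^\an$ is the inverse limit of the dual complexes of the higher models.

A \emph{model function} is a function $f_D(v)=v(D)$, where $D$ is a vertical $\R$-divisor on a higher model. Model functions are dense in $C^0(X^\an)$. They are spanned by the functions $\log|\mathfrak a|$, where $\mathfrak a$ is an ideal cosupported on $\X_0$. We call $f_D$ \emph{positive} if $\LL+D$ is relatively ample on some higher model. Every model function has the form $c(\psi-\psi')$ with $\psi,\psi'$ positive. The continuous $\theta$-psh functions are the uniform limits of positive model functions.

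If $D_1,\dots,D_n$ live on $\X'$ and $\X'_0=\sum b_EE$, one defines
$$\bigwedge_i(\theta+dd^cf_{D_i})=\sum_Eb_E\big((\LL+D_1)\cdots(\LL+D_n)\cdot E\big)\,\delta_{x_E},$$
where $x_E$ is the divisorial point of $E$. This extends to continuous $\theta$-psh functions, and it takes uniform limits to weak limits. We again write $\MA(u)=(\theta+dd^cu)^n/V$.

\begin{itemize}
\item[(P3)] For every probability measure $\mu_0$ on $\Gamma$ there is a continuous $\theta$-psh function $\varphi_0$, unique up to a constant, with $\MA(\varphi_0)=\mu_0$. This is the main theorem of \cite{BFJ15}, whose algebraicity hypothesis was removed in \cite{BGJKM20}.
\end{itemize}

\section{The hybrid space}\label{secHybrid}

Over a closed disk, $X^\hyb=X\sqcup X^\an$ is a compact Hausdorff space \cite{BJ17}. A model function $f=f_D$ extends continuously to $X^\hyb$ by $\tilde f=g_D/\ell$. In particular, $\Log$ extends continuously by $r$. If $\psi$ is positive, we choose $g_D$ so that $\theta+dd^cg_D$ extends to a K\"ahler form on the model. Then $\tilde\psi$ is a potential on each $X_t$. Every $\tilde f$ can be written as $c(\tilde\psi-\tilde\psi')$ with $\tilde\psi,\tilde\psi'$ of this kind.

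Functions $u_j$ on $X_{t_j}$ converge \emph{uniformly} to $u\in C^0(X^\an)$ if $\sup|u_j-\hat u|\to0$ for a continuous extension $\hat u$ of $u$ to $X^\hyb$. By compactness, the choice of extension does not matter. The next lemma is a form of a result of Favre \cite{Fav20}.

\begin{lem}\label{lemMixed}
For $1\le i\le n$, let $u^i_j$ be potentials on $X_{t_j}$ that converge uniformly to continuous $\theta$-psh functions $u^i$. Then $\bigwedge_i\theta_{u^i_j}\to\bigwedge_i(\theta+dd^cu^i)$ weakly on $X^\hyb$.
\end{lem}

\begin{proof}
It is enough to test against $\tilde f=c(\tilde\psi-\tilde\psi')$. By integration by parts, replacing one $u^i_j$ by another potential $u'$ changes the integral by at most $2|c|V\sup|u_j^i-u'|$. So we may assume that $u^i_j=\tilde\psi^i$ with $\psi^i$ positive.

Choose $\X'$ on which $f$ and all the $\psi^i$ are defined. The product is then a smooth semipositive form $\Omega$ on $\X'$, and $\Omega|_{X_t}\to\sum b_E\Omega|_E$ weakly on $\X'$. The limit does not charge the intersections of the components. The function $\tilde f$ is bounded, and it tends to $f(x_E)$ locally uniformly near the remaining points of $E$. The result follows.
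\end{proof}

\begin{lem}\label{lemSmallBoxes}
Given $F\in C^0(X^\hyb)$ and $\delta>0$, there is $R\ge1$ such that, for small $t$ and all $x\in X_t$, the oscillation of $F$ on $B_x(e^{-R\ell})$ is at most $\delta$.
\end{lem}

\begin{proof}
By density and linearity we may assume that $F$ extends $\log|\mathfrak a|$, with $t^N\in\mathfrak a$. In terms of local generators $f_i$ of $\mathfrak a$, we have $F=\ell^{-1}\log\max|f_i|+o(1)$ and $\max|f_i|\ge ce^{-N\ell}$. Each $f_i$ varies by $O(e^{-R\ell})$ on $B_x(e^{-R\ell})$, so $R=N+1$ works.
\end{proof}

\begin{lem}\label{lemAdmissible}
Every sequence of smooth positive probability measures satisfying \eqref{eqGrowth} has an admissible subsequence. The limits of admissible sequences are exactly the probability measures on $\Gamma$.
\end{lem}

\begin{proof}
Let $\X'$ be a higher model, and let $A$ be $K_{\X'}+\X'_{0,\mathrm{red}}$ minus the pullback of $K_\X+\X_0$. On the dual complex of $\X'$, the function $f_A$ is the log discrepancy of $(\X,\X_0)$. So it is nonnegative and vanishes exactly on $\Gamma$ \cite[Section 5]{BJ17}. The measure $e^{2g_A}dV$ is comparable to a logarithmic volume form of $\X'$, so its mass is $O(\ell^n)$. By \eqref{eqGrowth}, $\mu_j\{\tilde f_A>\delta\}\to0$ for every $\delta>0$.

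As $\X'$ is arbitrary, every weak cluster point of $(\mu_j)$ is supported on $\Gamma$. Hence $\mu_j$ converges as soon as $\Log_*\mu_j$ does, and this happens along a subsequence.

Conversely, let $\xi\in\Gamma$. Choose $x\in X_t$ with $\Log x=\xi+O(1/\ell)$, and push a fixed smooth probability measure on $P_1$ forward by $B_x$. The result is at most $C\,dV$ and tends to $\delta_\xi$. Convex combinations of these measures approximate any probability measure on $\Gamma$. We make them positive by mixing in the normalization of $dV$ with a weight tending to $0$.
\end{proof}

We will use three simple facts about an admissible sequence $\mu_j\to\mu_0$.
\begin{itemize}
\item If the $h_j$ are smooth and $|h_j|\le1$, then along a subsequence $h_j\mu_j\to h\mu_0$ with $|h|\le1$. To see this, apply Lemma \ref{lemAdmissible} to the normalization of $(2+h_j)\mu_j$.
\item We have $f_j\to f$ strongly if and only if, for each $\delta>0$, some $g\in C^0(X^\hyb)$ satisfies $\|f-g\|_2\le\delta$ and $\limsup\|f_j-g\|_2\le\delta$. In particular, inner products of strongly convergent sequences converge.
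\item Every $h\in L^\infty(\mu_0)$ is a strong limit of uniformly bounded smooth functions $h_j$. These are obtained by approximating $h$ by smooth functions on $\R^I$ and composing with $\Log$. If $h$ has mean zero, we can subtract the means of the $h_j$.
\end{itemize}

\section{Sections and potentials}\label{secSections}

\subsection{Sections of fixed degree}
We start with a Bernstein inequality. The argument is well known, see \cite{FY97}.

\begin{lem}\label{lemBernstein}
Let $Q\subset\C^N$ be compact, and let $F(w,q)$ be holomorphic near $\overline{P_3}\times Q$. For every $r\in(0,1]$ there is $C$ such that $\sup_{P_2}|F(\cdot,q)|\le C\sup_{P_r}|F(\cdot,q)|$ for all $q\in Q$.
\end{lem}

\begin{proof}
Work near $q_0\in Q$, and write $F=\sum a_\beta(q)w^\beta$ with $|a_\beta|\le C3^{-|\beta|}$. The ideal generated by the germs $a_\beta$ at $q_0$ is generated by those with $|\beta|\le k$, for some $k$. By Cartan's division theorem with bounds \cite[II.D]{GR65}, on a fixed neighborhood of $q_0$ we can write each $a_\beta$ as a combination of these generators with coefficients bounded by $C3^{-|\beta|}$. So $\sup_{P_2}|F(\cdot,q)|\le C\max_{|\beta|\le k}|a_\beta(q)|$ there. Now use the Cauchy estimates on $P_r$.
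\end{proof}

For a nonzero $s\in H^0(X_t,mL)$, put $S_s(x)=\sup_{B_x(1)}\log|s|$.

\begin{lem}\label{lemSections}
For every $m$ there are $C_m,\alpha_m>0$ such that, for small $t$ and all nonzero $s\in H^0(X_t,mL)$,
$$|S_s(x)-S_s(x')|\le C_m(1+\ell\,|\Log x-\Log x'|),\qquad \int_{X_t}e^{\alpha_m(S_s-\log|s|)}dV\le C_m\ell^n.$$
\end{lem}

\begin{proof}
Finitely many sections $e_i$ of $m\LL$ span $H^0(X_t,mL)$ for all small $t\ne0$. Trivialize $\LL$ on each chart. Apply Lemma \ref{lemBernstein} to $\sum c_ie_i(B_x(w))$, with parameters $x\in U_a$ and $|c|=1$. We get
\begin{equation}\label{eqDoubling}
\sup_{B_x(2)}\log|s|\le\sup_{B_x(r)}\log|s|+C_{m,r}.
\end{equation}
For a small fixed $r$, the inequality $d(x,x')\le r$ implies $B_{x'}(r)\subset B_x(1)$, and so $S_s(x')\le S_s(x)+C_m$. Iterating along a path and using Lemma \ref{lemDistance} gives the first claim.

By \eqref{eqDoubling}, the function $\log|s|\circ B_x-S_s(x)$ differs by $O(1)$ from a psh function on $P_2$ that is at most $C_m$ and has supremum $0$ on $P_1$. Such psh functions form a relatively compact family. So their exponentials have a fixed negative power with uniformly bounded integral over $P_1$ \cite{Zer01}. On $B_x(1)$ we have $S_s\le S_s(x)+C_m$, and $O(\ell^n)$ sets $B_x(1)$ cover $X_t$. This gives the second claim.
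\end{proof}

\subsection{Peak sections and the uniform estimate}

\begin{lem}\label{lemPeak}
There are $m_0$ and $C$ with the following property. For every potential $u$ on $X_t$, every integer $q\ge1$ and every $x\in X_t$, there is $s\in H^0(X_t,(q+m_0)L)$ with
$$|s|^2e^{-2q\ell u}(x)=1,\qquad\int_{X_t}|s|^2e^{-2q\ell u}dV\le e^{C\ell}.$$
\end{lem}

\begin{proof}
We use the theorems of Ohsawa--Takegoshi and H\"ormander, as in \cite{Dem12}. Extension from the center of $P_1$ gives a section $\sigma$ on $B_x(1)$ with $|\sigma|^2e^{-2q\ell u}(x)=1$ and $\int|\sigma|^2e^{-2q\ell u}dV\le C$. Let $\chi$ be a fixed cutoff function on $P_1$ that equals $1$ on $P_{1/2}$.

Let $Z$ be the coordinates of the chart. Cutting off $\log|Z-Z(x)|$ gives a function $\tau\le0$ on $\X$ with a logarithmic pole at $x$ and $dd^c\tau\ge-C\theta$. Since $|z_i(x)|\ge c|t|$, on the support of $\bar\partial\chi$ we have $\tau\ge-\ell-C$ and $|\bar\partial\chi|_\theta\le Ce^\ell$.

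Give $K_{X_t}$ the metric defined by $dV$. It extends smoothly over $\X$, so its curvature is bounded by $C\theta$. If $m_0$ is large, the bundle $(q+m_0)L-K_{X_t}$ with the weight $e^{-2q\ell u-2n\tau}$ therefore has curvature at least $\theta$. So we can solve $\bar\partial\sigma'=\sigma\bar\partial\chi$ with
$$\int|\sigma'|^2e^{-2q\ell u-2n\tau}dV\le Ce^{(2n+2)\ell}.$$
As $e^{-2n\tau}$ is not integrable at $x$, we have $\sigma'(x)=0$. Take $s=\chi\sigma-\sigma'$.
\end{proof}

\begin{prop}\label{propOsc}
Let $A\ge0$. If $\MA(\varphi)$ is positive and $\MA(\varphi)\le e^{A\ell}dV$, then $\osc\varphi\le C(1+A)$, with $C$ independent of $A$.
\end{prop}

\begin{proof}
Let $u$ be a potential with $\sup u=u(x)=0$, and take $s$ from Lemma \ref{lemPeak} with $q=1$. Then $S_s(x)\ge0$. Lemma \ref{lemSections} gives $S_s\ge-C\ell$ everywhere, and hence $\int|s|^{-\alpha}dV\le e^{C\ell}$ for a fixed $\alpha>0$. Define $\beta\in(0,1)$ by $2\beta/(1-\beta)=\alpha$. H\"older's inequality gives
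$$\int e^{-2\beta\ell u}dV\le\Big(\int|s|^2e^{-2\ell u}dV\Big)^\beta\Big(\int|s|^{-\alpha}dV\Big)^{1-\beta}\le e^{C\ell}.$$
By decreasing smooth approximation \cite{BK07}, $\int e^{-2\beta U}dV\le e^{C\ell}$ for every $\theta$-psh function $U$ on $X_t$ with $\sup U=0$.

Put $\Lambda=(1+A)\ell$. By Jensen's inequality,
$$\int e^{-2\beta U/\Lambda}\MA(\varphi)\le e^{(A+C)\ell/\Lambda}\le e^{1+C}.$$
Now (P1), applied to $\vartheta=\theta/\Lambda$, gives $\osc(\ell\varphi/\Lambda)\le C$.
\end{proof}

\subsection{Lipschitz majorants}
The next result is where the proof of Theorem \ref{thmB} needs subpolynomial growth rather than polynomial growth.

\begin{prop}\label{propMajorant}
Let $\mu_j$ be admissible, let $\varphi_j$ be potentials on $X_{t_j}$, and let $\varepsilon>0$. There are a constant $C_\varepsilon$ and $C_\varepsilon$-Lipschitz functions $F_j$ on $\R^I$ such that, for large $j$,
$$\varphi_j\le F_j\circ\Log,\qquad\int(F_j\circ\Log-\varphi_j)\,d\mu_j\le\varepsilon.$$
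\end{prop}

\begin{proof}
We drop the index $j$. Fix $q$, and put $m=q+m_0$. Let $s_1,\dots,s_N$ be an orthonormal basis of $H^0(X_t,mL)$ for the norm $\int|s|^2e^{-2q\ell\varphi}d\mu$. Put $b=\max_i\log|s_i|$ and $S=\max_iS_{s_i}\ge b$.

For large $j$ we have $\mu\le e^\ell dV$. So Lemma \ref{lemPeak} gives $\sum|s_i|^2e^{-2q\ell\varphi}\ge e^{-C\ell}$ everywhere, with $C$ independent of $q$. The integral of the left side against $\mu$ is $N$. Using Jensen's inequality for the second bound, we get
$$q\ell\varphi\le b+C\ell+\log N,\qquad\int(b-q\ell\varphi)\,d\mu\le\log N.$$
By Jensen's inequality again, Lemma \ref{lemSections} and \eqref{eqGrowth},
$$\alpha_m\int(S-b)\,d\mu\le\log\sum_i\int e^{\alpha_m(S_{s_i}-\log|s_i|)}d\mu=o(\ell).$$
So $u=(S+C\ell+\log N)/q\ell$ satisfies $u\ge\varphi$ and $\int(u-\varphi)\,d\mu\le C/q+o(1)$.

Lemma \ref{lemSections} also gives $|u(x)-u(x')|\le C_m(\ell^{-1}+|\Log x-\Log x'|)$. Hence
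$$F(\xi)=\sup_x\big(u(x)-C_m|\xi-\Log x|\big)$$
is $C_m$-Lipschitz and satisfies $u\le F\circ\Log\le u+C_m/\ell$. Take $q>2C/\varepsilon$.
\end{proof}

\section{Uniform estimates}\label{secEstimates}

In this section $\omega=\theta_\varphi$ is a K\"ahler form on $X_t$ with $\mu=\MA(\varphi)\le e^{A\ell}dV$. Constants may depend on $A$, but not on $t$ or $\mu$. Norms and means are taken with respect to $\mu$. Put
$$\Delta f=\frac{n\ell\,dd^cf\wedge\omega^{n-1}}{\omega^n},\qquad\E(f,g)=-\int f\Delta g\,d\mu,\qquad \E(f)=\E(f,f).$$
Then $\Delta$ is $\ell/2\pi$ times the Laplace--Beltrami operator. Let $G$ be the inverse of $-\Delta$ on functions of mean zero. For any potential $\rho$, the inequality of arithmetic and geometric means gives
\begin{equation}\label{eqAMGM}
\Delta(\rho-\varphi)=\operatorname{tr}_\omega\theta_\rho-n\ \ge\ n\Big(\frac{\MA(\rho)}{\mu}\Big)^{1/n}-n\ \ge\ \log\frac{\MA(\rho)}\mu.
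\end{equation}

\subsection{Two maximum principles}

\begin{lem}\label{lemMax}
Let $0<\eta\le2^{-n-2}$, and let $f$ be a smooth function with $\mu\{f\ge b\}\le\eta$.
\begin{enumerate}
\item If $\Delta f\ge-a$ with $a>0$, then $\sup f\le b+Ca\,\eta^{1/n}\log\eta^{-1}$.
\item If $f=u-\varphi$ for a potential $u$, then $\sup f\le b+C\eta^{1/n}(\log\eta^{-1}+\osc u)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z=\{f\ge b\}$. Choose a smooth $\chi$ with $\eta\le\chi\le1$, $\chi=1$ on $Z$, and $\int\chi\,d\mu\le3\eta$. Solve $\MA(\rho)=\chi\mu/\int\chi\,d\mu$. Then $\MA(\rho)\le\mu/\eta$, so $\osc\rho\le C\log\eta^{-1}$ by Proposition \ref{propOsc}. On $Z$ we have $\MA(\rho)\ge\mu/3\eta$.

For (1), inequality \eqref{eqAMGM} gives $\Delta(\rho-\varphi)\ge\frac16\eta^{-1/n}$ on $Z$. So $f+7a\eta^{1/n}(\rho-\varphi)$ has positive Laplacian on $Z$, and its maximum is attained outside $Z$. Thus $\sup f\le b+7a\eta^{1/n}\osc(\rho-\varphi)$.

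For (2), put $\delta=(4\eta)^{1/n}\le\frac12$. At a maximum point of $(1-\delta)u+\delta\rho-\varphi$ we have $\omega\ge\delta\theta_\rho$, and so $\mu\ge4\eta\MA(\rho)$. This point is therefore outside $Z$, and $\sup f\le b+\delta\osc(\rho-u)$.
\end{proof}

\begin{cor}\label{corWeyl}
Let $(f_k)$ be an orthonormal eigenbasis of $-\Delta$, and let $\kappa\ge2$. Then $\sum f_k^2\le C(\kappa\log\kappa)^n$ everywhere, where the sum is over the eigenvalues that are at most $\kappa$. In particular, there are at most $C(\kappa\log\kappa)^n$ such eigenvalues.
\end{cor}

\begin{proof}
Let $W$ be the span of these eigenfunctions. The supremum of the sum is $M^2$, where $M$ is the maximum of $\sup f$ over $f\in W$ with $\|f\|_2=1$. Let $f$ attain this maximum. Since $\Delta f\in W$, we have $|\Delta f|\le\kappa M$. Also $\mu\{f\ge\eta^{-1/2}\}\le\eta$. So Lemma \ref{lemMax}(1) gives
$$M\le\eta^{-1/2}+C\kappa M\eta^{1/n}\log\eta^{-1}.$$
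Take $\eta=(c/(\kappa\log\kappa))^n$ with $c$ so small that the last term is at most $M/2$.
\end{proof}

\subsection{Linearization}
Let $h$ be smooth, with $|h|\le1$ and mean zero, and let $0<s\le\frac12$. Define $\varphi^s$ and $v$ by
$$\MA(\varphi^s)=(1+sh)\mu,\qquad\int(\varphi^s-\varphi)\,d\mu=0,\qquad v=\frac{\varphi^s-\varphi}s.$$
For a fixed metric, $v\to-Gh$ as $s\to0$. We show that this convergence is uniform over all our metrics.

\begin{prop}\label{propLinear}
We have $\|Gh\|_\infty\le C$ and
$$\|v+Gh\|_2^2+\E(v+Gh)\le Cs.$$
In particular, the positive eigenvalues of $-\Delta$ are at least $1/C$.
\end{prop}

\begin{proof}
Put $w=v+Gh$. It has mean zero. By \eqref{eqAMGM}, $\Delta v\ge s^{-1}\log(1+sh)\ge h-s$. So
\begin{equation}\label{eqSubsolution}
\Delta w\ge-s.
\end{equation}

Let $a_1$ be the supremum of $\sup f$ over the smooth $f$ of mean zero with $\Delta f\ge-1$. Let $a_2$ be the supremum of $\|Gh\|_\infty$ over all $h$ as above. Both are finite, since the Green function of $\omega$ is integrable and bounded below. We first bound them uniformly.

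By \eqref{eqSubsolution}, $w\le sa_1$. By Proposition \ref{propOsc}, $|v|\le C/s$. Applying this to both $h$ and $-h$ gives
$$a_2\le sa_1+C/s.$$
If $f$ has mean zero and $\Delta f\ge-1$, then $\|\Delta f\|_1\le2$. Since $\int fh\,d\mu=-\int\Delta f\cdot Gh\,d\mu$ for $h$ of mean zero, we get $\|f\|_1\le4a_2$. Lemma \ref{lemMax}(1), with $\eta=2^{-n-2}$ and $b=4a_2/\eta$, now gives
$$a_1\le C(1+a_2).$$
Taking $s$ to be a small constant in these two inequalities, we conclude that $a_1,a_2\le C$.

Now let $s$ be arbitrary. From $w\le Cs$ and $\int w\,d\mu=0$ we get $\|w\|_1\le Cs$, and so $\|v\|_1\le C$. We still need a lower bound for $w$. Let $\Delta^s$ be the operator attached to $\theta_{\varphi^s}$. Exchanging the two metrics in \eqref{eqAMGM} gives
$$\Delta^s(-v)\ge-s^{-1}\log(1+sh)\ge-1.$$
The bound on $a_1$ also holds for the measure $(1+sh)\mu\le e^{(A+1)\ell}dV$. Hence $-v\le C+2\|v\|_1\le C$, and therefore $|w|\le C$.

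It follows that $\|w\|_2^2\le\|w\|_\infty\|w\|_1\le Cs$. Finally, $\Delta w+s$ is nonnegative with integral $s$, so
$$\E(w)=\int(-w)(\Delta w+s)\,d\mu\le Cs.\qedhere$$
\end{proof}

\section{Convergence of the potentials}\label{secPotentials}

In this section we prove Theorem \ref{thmB}. For large $j$ we have $\mu_j\le e^{\ell_j}dV$, so Section \ref{secEstimates} applies with $A=1$. We begin with convergence in energy.

\begin{lem}\label{lemEnergy}
For every $\varepsilon>0$ there is a positive model function $\psi$ with $|\psi-\varphi_0|\le\varepsilon$ and $\limsup_jI(\varphi_j,\tilde\psi)\le3\varepsilon$.
\end{lem}

\begin{proof}
Choose $C_\varepsilon$ and $F_j$ by Proposition \ref{propMajorant}. They do not depend on $\psi$. For any positive $\psi$,
$$I(\varphi_j,\tilde\psi)\le\varepsilon+\int(F_j\circ\Log)\,\big(\MA(\tilde\psi)-\mu_j\big)-\int\tilde\psi\,\big(\MA(\tilde\psi)-\mu_j\big).$$
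Let $W_1$ be the Kantorovich distance, which metrizes weak convergence of probability measures on a compact subset of $\R^I$. By Lemma \ref{lemMixed},
$$\limsup_jI(\varphi_j,\tilde\psi)\le\varepsilon+C_\varepsilon W_1\big(r_*\MA(\psi),\mu_0\big)-\int\psi\,\big(\MA(\psi)-\mu_0\big).$$
As $\psi\to\varphi_0$ uniformly, $\MA(\psi)\to\mu_0$ weakly, so the last two terms tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\varepsilon>0$ be small, take $\psi$ from Lemma \ref{lemEnergy}, and put $f_j=\varphi_j-\tilde\psi$. Below, $C$ does not depend on $\varepsilon$ or $R$. The normalizations give $\limsup|\int f_j\,d\mu_j|\le\varepsilon$.

Let $R\ge1$, and let $\nu\le e^{R\ell_j}dV$ be a smooth positive probability measure on $X_{t_j}$. By Proposition \ref{propOsc}, $\nu=\MA(\rho)$ with $\osc\rho\le CR$. So (P2) gives, for large $j$ and uniformly in $\nu$,
\begin{equation}\label{eqTest}
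\Big|\int f_j\,d\nu\Big|\le CR\,\varepsilon^\gamma.
\end{equation}
Let $\hat\varphi_0$ be a continuous extension of $\varphi_0$ to $X^\hyb$.

We first bound $\varphi_j$ from below. Apply \eqref{eqTest} to the measures $(1+h/2)\mu_j$, with $h$ smooth, of mean zero, and $|h|\le1$. This gives $\|f_j\|_1\le\eta^2$, where $\eta=C\varepsilon^{\gamma/2}$. So $\mu_j\{-f_j\ge\eta\}\le\eta$, and Lemma \ref{lemMax}(2) gives
$$\sup(\tilde\psi-\varphi_j)\le\eta+C\eta^{1/n}\log\eta^{-1}.$$
Letting $\varepsilon\to0$, we get $\limsup_j\sup(\hat\varphi_0-\varphi_j)\le0$.

For the upper bound, fix $\delta>0$, and choose $R$ by applying Lemma \ref{lemSmallBoxes} to $\hat\varphi_0$. Note that $R$ does not depend on $\varepsilon$. Given $x\in X_{t_j}$, let $\nu'$ be a smooth probability measure on $B_x(e^{-R\ell_j})$, obtained by rescaling a fixed radial one. Then $\nu'\le Ce^{2nR\ell_j}dV$. Applying \eqref{eqTest} to $\mu_j$ and to $(\nu'+\mu_j)/2$ gives $\int f_j\,d\nu'\le CR\varepsilon^\gamma$.

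The function $\ell_j\varphi_j$ becomes psh on $B_x(1)$ after adding a bounded local potential of $\theta$. So the mean value inequality gives, uniformly in $x$,
\begin{align*}
\varphi_j(x)\le\int\varphi_j\,d\nu'+o(1)&\le\int\tilde\psi\,d\nu'+CR\varepsilon^\gamma+o(1)\\
&\le\hat\varphi_0(x)+\delta+\varepsilon+CR\varepsilon^\gamma+o(1).
\end{align*}
Let $j\to\infty$, then $\varepsilon\to0$, and then $\delta\to0$.
\end{proof}

\section{Convergence of the spectrum}\label{secSpectrum}

Let $\Delta_j$, $\E_j$ and $G_j$ be the objects of Section \ref{secEstimates} for the metric $\omega_j$. Let $\kappa_{j,k}=\frac{\ell_j}{2\pi}\lambda_k(\omega_j)$ be the eigenvalues of $-\Delta_j$, with orthonormal eigenfunctions $f_{j,k}$ and $f_{j,0}=1$. We write $\kappa_k=\kappa_k(\mu_0)$.

\subsection{Approximation by model functions}
Theorem \ref{thmB} and Lemma \ref{lemMixed} show that, for model functions $f$ and $g$,
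\begin{equation}\label{eqGram}
\E_j(\tilde f,\tilde g)\to\E_0(f,g),\qquad\int\tilde f\tilde g\,d\mu_j\to\int fg\,d\mu_0.
\end{equation}
In particular, $\E_0$ is symmetric and nonnegative.

\begin{lem}\label{lemKey}
Let $h_j$ be smooth functions of mean zero with $|h_j|\le1$, and suppose that $h_j\mu_j\to h\mu_0$ weakly. Define $\varphi_0^s$ as in Theorem \ref{thmC}.
\begin{enumerate}
\item The limit $G_0h:=-\lim_{s\downarrow0}(\varphi_0^s-\varphi_0)/s$ exists in $L^2(\mu_0)$, and $G_jh_j\to G_0h$ strongly.
\item For every $\varepsilon>0$ there is a model function $g$ with
$$\limsup_j\big(\|G_jh_j-\tilde g\|_2^2+\E_j(G_jh_j-\tilde g)\big)\le\varepsilon.$$
\end{enumerate}
\end{lem}

\begin{proof}
For $0<s\le\frac12$, the sequence $(1+sh_j)\mu_j$ is admissible with limit $(1+sh)\mu_0$. By Theorem \ref{thmB}, $\varphi_j^s\to\varphi_0^s$ uniformly. (Normalizing with respect to $\mu_j$ only adds a convergent sequence of constants.) So $v_j^s=(\varphi_j^s-\varphi_j)/s$ converges uniformly to $v^s=(\varphi_0^s-\varphi_0)/s$. Proposition \ref{propLinear} gives
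\begin{equation}\label{eqClose}
\|v_j^s+G_jh_j\|_2^2+\E_j(v_j^s+G_jh_j)\le Cs.
\end{equation}
Hence
$$\|v^s-v^{s'}\|_2=\lim_j\|v_j^s-v_j^{s'}\|_2\le C(\sqrt s+\sqrt{s'}).$$
So $G_0h$ exists. A continuous extension of $-v^s$ is within $C\sqrt s$ of $G_0h$, and of $G_jh_j$ for large $j$. This proves (1).

For (2), choose positive model functions $\psi$ and $\psi'$ within $\delta s$ of $\varphi_0$ and $\varphi_0^s$. Put $g=(\psi-\psi')/s$. Then $|v_j^s+\tilde g|\le3\delta$ for large $j$. For any two potentials $u,u'$ we have $\|\Delta_j(u-u')\|_1\le2n$, since $\operatorname{tr}_{\omega_j}\theta_u$ is nonnegative with integral $n$. So
$$\E_j(v_j^s+\tilde g)\le3\delta\cdot4n/s.$$
Combine this with \eqref{eqClose}, choosing first $s$ and then $\delta$ small.
\end{proof}

\subsection{Eigenvalues}

\begin{proof}[Proof of Theorem \ref{thmA}]
Let $W$ be a space of model functions as in \eqref{eqMinMax}, and extend a basis of $W$ to $X^\hyb$. By \eqref{eqGram} and the min--max principle on $X_{t_j}$, $\limsup_j\kappa_{j,k}$ is at most the largest Rayleigh quotient on $W$. Hence $\limsup_j\kappa_{j,k}\le\kappa_k$.

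Conversely, suppose that $\kappa=\liminf_j\kappa_{j,k}$ is finite. Pass to a subsequence on which $\kappa_{j,k}\to\kappa$ and $\kappa_{j,i}$ has a limit $\kappa_i'\le\kappa$ for each $i\le k$. By Corollary \ref{corWeyl}, the functions $f_{j,1},\dots,f_{j,k}$ are uniformly bounded. So we may also assume that each $f_{j,i}\mu_j$ converges weakly.

Since $f_{j,i}=G_j(\kappa_{j,i}f_{j,i})$, Lemma \ref{lemKey}(2) gives model functions $g_i$ with
$$\limsup_j\big(\|f_{j,i}-\tilde g_i\|_2^2+\E_j(f_{j,i}-\tilde g_i)\big)\le\varepsilon.$$
Put $g_0=1$. By \eqref{eqGram}, the Gram matrix of $g_0,\dots,g_k$ in $L^2(\mu_0)$ is within $O(\sqrt\varepsilon)$ of the identity. Their Gram matrix for $\E_0$ is within $O(\sqrt\varepsilon)$ of $\operatorname{diag}(\kappa_0',\dots,\kappa_k')$. Using their span in \eqref{eqMinMax} and letting $\varepsilon\to0$, we get $\kappa_k\le\kappa$.
\end{proof}

\subsection{The limiting operator}

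\begin{proof}[Proof of Theorem \ref{thmC}]
By Lemma \ref{lemAdmissible}, $\mu_0$ is the limit of an admissible sequence. Fix any such sequence. Every bounded $h$ of mean zero is a strong limit of uniformly bounded smooth functions $h_j$ of mean zero. After scaling, Lemma \ref{lemKey}(1) defines $G_0h$, in a way that does not depend on the sequence, and shows that $G_jh_j\to G_0h$ strongly.

The $G_j$ are linear, symmetric and nonnegative, and they are uniformly bounded on $L^2$ by Proposition \ref{propLinear}. So $G_0$ extends to a bounded nonnegative self-adjoint operator on the functions of mean zero in $L^2(\mu_0)$. For a model function $g$ we have $\int h_j\tilde g\,d\mu_j=\E_j(G_jh_j,\tilde g)$. The Cauchy--Schwarz inequality and \eqref{eqGram} give
$$\langle h,g\rangle^2\le\E_0(g,g)\,\langle G_0h,h\rangle.$$
By density this holds for all $h\in L^2(\mu_0)$ of mean zero, so $G_0$ is injective. Define $\Delta_0$ to be $0$ on the constants and $-G_0^{-1}$ on their orthogonal complement. Then (2) holds for $s\downarrow0$, and replacing $h$ by $-h$ gives it for $s\uparrow0$.

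Pass to a subsequence such that $f_{j,k}\mu_j\to f_k\mu_0$ for every $k$ with $\kappa_k<\infty$. This is possible by Corollary \ref{corWeyl}, which also shows that the $f_k$ are bounded. Apply Lemma \ref{lemKey}(1) to the identity $f_{j,k}=\kappa_{j,k}G_jf_{j,k}$, for $k\ge1$. It shows that $f_{j,k}\to f_k$ strongly and $f_k=\kappa_kG_0f_k$. So the $f_k$ are orthonormal eigenfunctions of $-\Delta_0$.

We claim that they form a basis. Let $h$ be bounded and orthogonal to $f_0,\dots,f_{k-1}$, and let $h_j\to h$ be as above. Then $\langle h_j,f_{j,i}\rangle\to0$ for $i<k$, so
$$\langle G_0h,h\rangle=\lim_j\langle G_jh_j,h_j\rangle\le\|h\|_2^2/\kappa_k,$$
where $1/\infty=0$. Since the $f_i$ are bounded, this extends to every $h\in L^2(\mu_0)$ orthogonal to them. Theorem \ref{thmA} and Corollary \ref{corWeyl} give the counting bound in (1), so $\kappa_k\to\infty$. Hence $G_0$ vanishes on the orthogonal complement of all the $f_k$. As $G_0$ is injective, this complement is zero. This proves (1) and the statement about eigenfunctions in (3).

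Finally, expand $e^{\tau\Delta_j}g$ and $\operatorname{Tr}e^{\tau\Delta_j}$ in the basis $(f_{j,k})_k$. Along our subsequence each term converges, and the terms with $\kappa_k=\infty$ tend to $0$. The tails are uniformly small by Corollary \ref{corWeyl}. The limits are $e^{\tau\Delta_0}g$ and $\operatorname{Tr}e^{\tau\Delta_0}$. They do not depend on the subsequence, so the whole sequence converges.
\end{proof}

\end{document}
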